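# Steady isentropic Navier–Stokes flows with arbitrarily large inflow and outflow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove existence of steady weak solutions of the three-dimensional compressible Navier–Stokes equations with pressure $A\rho^\gamma$, $\gamma>3$, and arbitrarily large boundary velocity and inflow density. When the boundary is connected and mass enters the domain, a solution exists if and only if the outflow boundary is nonempty. We also treat arbitrarily fast impermeable walls. Previous large-data results for these problems required a hard-sphere pressure, which bounds the density a priori.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded smooth domain with outer normal $n$. We study

$$\operatorname{div}(\rho u)=0,\qquad \operatorname{div}(\rho u\otimes u)+\nabla p=\mu\Delta u+(\mu+\lambda)\nabla\operatorname{div}u+\rho f,\qquad p=A\rho^\gamma,$$

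$$u=u_B\ \text{ on }\partial\Omega,\qquad \rho=\rho_B\ \text{ on }\Gamma_{\rm in}.$$

Throughout, $A,\mu>0$, $\mu+\lambda\ge0$, $\gamma>3$, $f\in L^\infty(\Omega)$, $u_B\in C_c^2(\mathbb R^3)$ and $0\le\rho_B\in L^\infty(\partial\Omega)$. We write

$$a=u_B\cdot n=a^+-a^-,\qquad \Gamma_{\rm in}=\{a<0\},\qquad\Gamma_{\rm out}=\{a>0\},$$

and $S=\mu\nabla u+(\mu+\lambda)(\operatorname{div}u)I$. Unmarked integrals and norms are over $\Omega$.

A *weak solution* is a pair $0\le\rho\in L^{2\gamma}$, $u\in u_B+H^1_0$ satisfying

$$\int\rho u\cdot\nabla\varphi=\int_{\partial\Omega}(m-a^-\rho_B)\varphi\qquad(\varphi\in C^1(\overline\Omega)),\tag{1}$$

$$\int(S-\rho u\otimes u-pI):\nabla\varphi=\int\rho f\cdot\varphi\qquad(\varphi\in H^1_0).\tag{2}$$

Here the outgoing mass flux $m\in L^2(\partial\Omega)$ is some nonnegative function vanishing outside $\Gamma_{\rm out}$. By density, (1) holds for $\varphi\in W^{1,3/2}$.

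### Known results

For $u_B=0$, large-data existence is due to Lions [14]. After several improvements it was extended to all $\gamma>1$ by Plotnikov and Weigant [18]. For nonzero boundary velocity there are small-data results; see [15, 17] and their references.

The large-data results assume a hard-sphere law, in which $p(\rho)\to\infty$ at a finite density.

- Ciuperca, Feireisl, Jai and Petrov [4] treat tangential $u_B$. They describe the problem of a priori bounds for inhomogeneous boundary data as largely open.
- Feireisl and Novotný [7] treat inflow and outflow. They use an extension of $u_B$ with nonnegative divergence, which requires $\int_{\partial\Omega}a\ge0$.

In 2026, Muha, Nečasová, Pokorný, Trifunović and Webster [16] extended the latter result to fluid–structure interaction. They record that the stationary inflow–outflow theory is "only available in the hard-sphere framework".

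### New results

The *outer component* of $\partial\Omega$ is the boundary of the unbounded component of $\mathbb R^3\setminus\overline\Omega$. Consider three cases.

- **(I)** $\Gamma_{\rm out}$ meets the outer component.
- **(II)** $\Gamma_{\rm out}$ is nonempty and meets every component of $\partial\Omega$ that $\Gamma_{\rm in}$ meets.
- **(III)** $a\equiv0$, and a total mass $M>0$ is given.

**Theorem A.** *Let $\gamma>3$. In each of these cases there is a weak solution, with $\int\rho=M$ in case (III).*

There is no smallness assumption and no sign condition on $\int_{\partial\Omega}a$. Taking $\varphi=1$ in (1) shows that outflow is necessary if mass enters. Thus, *if $\partial\Omega$ is connected and $\int_{\partial\Omega}a^-\rho_B>0$, a weak solution exists if and only if $\Gamma_{\rm out}\neq\emptyset$.*

The main step is the following bound.

**Theorem B.** *Let $\gamma>3$ and assume (I), (II) or (III). Every weak solution, with $\int\rho\le M$ in case (III), satisfies*
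$$\|p\|_2+\|\nabla u\|_2^2\le R_0 .$$
*The constant $R_0$ depends only on the data, and on $\rho_B$ only through an upper bound for $\|\rho_B\|_\infty$.*

We make no claim for $\gamma\le3$, or for disconnected boundaries outside (I)–(III).

### Method

We start from the mechanism by which Feireisl and Kwon [6], following [2], obtain absorbing sets for open fluid systems. The extension of the boundary data in the energy inequality is chosen so that inertia is absorbed by dissipation and outflow produces a coercive pressure term. The momentum equation then spreads this pressure control. Their argument needs bounded density.

We let the extension depend on the solution in two ways. Its thickness is a critical radius determined by the pressure, in the spirit of [19]. Also, wherever the dissipation is at most comparable to the pressure work at the boundary, the extension near the inflow is $u$ itself, cut off. This removes from the energy balance both the work spent compressing the entering gas and the dissipation that it causes. The remaining input is of order $p^{1-1/\gamma}$ instead of $p$. A contradiction argument of Leray's type [13] then closes the estimate.

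## 2. Standard tools

Let $d(x)=\operatorname{dist}(x,\partial\Omega)$. Fix a smooth nonincreasing $\zeta$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. Put $H=p/(\gamma-1)$ and $h=H'$, so that $H+p=\rho h$. Since $\rho|\rho^{\gamma-1}-r^{\gamma-1}|\le|\rho^\gamma-r^\gamma|$,

$$\rho\,|h(\rho)-h(r)|\lesssim|p(\rho)-p(r)|\qquad(\rho,r\ge0).\tag{3}$$

We use Hardy's inequality $\|v/d\|_2\lesssim\|\nabla v\|_2$ on $H^1_0$ and the following classical facts.

**(T1)** For $x\in\partial\Omega$, small $r$ and $0\le\sigma\le r/10$, the set $O=\Omega\cap B(x,r)\cap\{d>\sigma\}$ is star-shaped with respect to a ball of radius $r/10$. On such sets, on balls, and on $\Omega$, the scaled Poincaré, Sobolev and trace inequalities hold uniformly. So does Nečas's inequality [8, Ch. III]:
$$\|q-q_O\|_{L^2(O)}\lesssim\|\nabla q\|_{H^{-1}(O)}.$$
The mean $q_O$ may be taken over any subset of comparable measure.

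**(T2)** For $1<q<\infty$, the Stokes problem $-\Delta z+\nabla\pi=F$, $\operatorname{div}z=0$, $z|_{\partial\Omega}=0$, $\int\pi=0$ has a solution with
$$\|z\|_{W^{2,q}}+\|\pi\|_{W^{1,q}}\lesssim\|F\|_q$$
[8, Ch. IV]. The same $W^{2,q}$ estimate holds for the Dirichlet Lamé system. The weak Neumann operator $1-\Delta$ is an isomorphism from $W^{1,q}$ onto $(W^{1,q'})^*$.

**(T3)** Let $x\in\partial\Omega$ and let $r$ be small. If $v\in H^1$ solves the homogeneous Stokes system in $\Omega\cap B(x,9r)$ and vanishes on $\partial\Omega\cap B(x,9r)$, then
$$|v|\lesssim d\,r^{-4}\|v\|_{L^1(\Omega\cap B(x,9r))}\quad\text{in }\Omega\cap B(x,8r).$$
This is the local boundary Lipschitz estimate [8, Ch. IV], [10], with the exponent lowered from 2 to 1 by the usual interpolation and iteration.

**(T4)** If $0\le\rho\in L^{2\gamma}_{\rm loc}$, $u\in H^1_{\rm loc}$ and $\operatorname{div}(\rho u)=0$, then
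$$\operatorname{div}(b(\rho)u)+(\rho b'-b)\operatorname{div}u=0$$
for $b=H$ and for $b=\rho\log\rho$ [5, 14].

## 3. The energy inequality

Let $\mathcal D$ be the set of Lipschitz functions on $\overline\Omega$ that vanish near $\partial\Omega\setminus\Gamma_{\rm in}$.

**Lemma 1.** *Let $0\le\rho\in L^{2\gamma}$ and $u\in u_B+H^1_0$ satisfy (1).*

*(a) For $b=H$ or $b=\rho\log\rho$, and $\varphi\in\mathcal D$,*
$$\int\big(\varphi(\rho b'-b)\operatorname{div}u-b\,u\cdot\nabla\varphi\big)=\int_{\partial\Omega}a^-b(\rho_B)\varphi .$$

*(b) There are $\eta_\varepsilon\in\mathcal D$ with $0\le\eta_\varepsilon\le1$ and $\eta_\varepsilon\to1$ in $\Omega$, such that $\limsup_{\varepsilon\to0}\int z\,u\cdot\nabla\eta_\varepsilon\le0$ for every $0\le z\in L^2$.*

*Proof.* (a) We extend across the inflow boundary, as in [3]. By (T4) and a partition of unity, it suffices to work near a point of $\Gamma_{\rm in}$. There the flow $\Psi(s,y)$ of $u_B$, with $y\in\Gamma_{\rm in}$, gives coordinates in which the exterior is $\{s<0\}$. The Jacobian is $a^-(y)J$, where $J=\exp\int_0^s\operatorname{div}u_B(\Psi)$.

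In the exterior put $u=u_B$ and $\rho=\rho_B(y)/J$. Integration in $s$ gives
$$\int_{\rm ext}\big(b\,u\cdot\nabla\varphi-\varphi(\rho b'-b)\operatorname{div}u\big)=\int_{\partial\Omega}a^-b(\rho_B)\varphi .$$
This also holds for $b(\rho)=\rho$, so by (1) the extended pair satisfies $\operatorname{div}(\rho u)=0$. Apply (T4) to it and subtract the exterior identity.

(b) Extend $a$ to be constant along normals, and set $\eta_\varepsilon=1-\zeta(d/\varepsilon)\zeta(a^-/\varepsilon)$. By Hardy's inequality, $(u-u_B)\cdot\nabla\eta_\varepsilon\to0$ in $L^2$. On the support of $\nabla\eta_\varepsilon$ we have $u_B\cdot\nabla d\le C\varepsilon$. Hence
$$u_B\cdot\nabla\eta_\varepsilon\le C\mathbf 1_{\{d<2\varepsilon\}}\big(1+\varepsilon^{-1}|\nabla a|\mathbf 1_{\{|a|<2\varepsilon\}}\big).$$
With $T_{2\varepsilon}$ denoting truncation at $\pm2\varepsilon$,
$$\int_{\partial\Omega\cap\{|a|<2\varepsilon\}}|\nabla a|^2=-\int_{\partial\Omega}T_{2\varepsilon}(a)\,\Delta_{\partial\Omega}a\lesssim\varepsilon .$$
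The majorant is therefore bounded in $L^2$. The measure of its support tends to zero, so it tends weakly to zero. ∎

**Lemma 2.** *Let $(\rho,u)$ be a weak solution. If $w\ge0$ and $U$ are Lipschitz and $U=wu_B$ on $\partial\Omega$, then*

$$\begin{aligned}\mu\int w|\nabla u|^2\le{}&\int\Big(\rho\big(\tfrac12|u|^2+h\big)u\cdot\nabla w-S:(u\otimes\nabla w)\Big)\\&+\int(S-\rho u\otimes u-pI):\nabla U+\int\rho f\cdot(wu-U)+C\sup_{\partial\Omega}w .\end{aligned}\tag{4}$$

*Proof.* Test (1) with $w|u|^2/2$. Since $\int_{\partial\Omega}m=\int_{\partial\Omega}a^-\rho_B$, this gives
$$\int\rho u\otimes u:\nabla(wu)\le\tfrac12\int\rho|u|^2u\cdot\nabla w+C\sup_{\partial\Omega}w .$$
Lemma 1 with $b=H$ and $\varphi=w\eta_\varepsilon$ gives
$$\int wp\operatorname{div}u\le\int Hu\cdot\nabla w+C\sup_{\partial\Omega}w .$$
Insert both inequalities in (2), tested with $wu-U$. ∎

**Lemma 3.** *For a weak solution and concentric balls $B_r\subset B_{2r}\Subset\Omega$,*
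$$\int_{B_r}\big(|\nabla u|^2+r^{-2}|u|^2\big)\lesssim r^{-5}\|u\|_{L^1(B_{2r})}^2+N^2,$$
*where $N=\|\rho|u|^2\|_{L^2(B_{2r})}+r\|\rho\|_{L^2(B_{2r})}$.*

*Proof.* Let $r\le s<s'\le2r$. Use (4) with $U=0$ and a cutoff $w$ between $B_s$ and $B_{s'}$. Since $\int\rho u\cdot\nabla w=0$, we may subtract from $h$ its value at the density whose pressure is the mean of $p$ over $B_{s'}$. By (3), (2) and Nečas's inequality,
$$\int_{B_s}|\nabla u|^2\lesssim(s'-s)^{-1}\|u\|_{L^2(B_{s'})}\big(\|\nabla u\|_{L^2(B_{s'})}+N\big).$$
On $B_{s'}$ we have $\|u\|_2\le e\|\nabla u\|_2+Ce^{-3/2}\|u\|_1$ for $0<e\le s'$. Taking $e$ to be a small multiple of $s'-s$ yields
$$\int_{B_s}|\nabla u|^2\le\tfrac12\int_{B_{s'}}|\nabla u|^2+C(s'-s)^{-5}\|u\|_{L^1(B_{2r})}^2+CN^2 .$$
The standard iteration [9, Ch. V] removes the first term on the right. The same interpolation inequality then bounds $\|u\|_{L^2(B_r)}$. ∎

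## 4. A boundary covering adapted to the pressure

Fix a weak solution for which
$$R=\|p\|_2+\|\nabla u\|_2^2$$
is large. Parameters $K\ge1$ and $0<\theta\le1/10$ will be chosen later. Constants $C$ and those implicit in $\lesssim$ depend only on the data, as in Theorem B. Constants $C_*$ may also depend on $K$ and $\theta$.

Define
$$\ell(x)=10^{-3}\sup\Big\{r\le R^{-1/2}:\int_{\Omega\cap B(x,r)}p^2\le1\Big\}.$$
This function is positive and $10^{-3}$-Lipschitz. Vitali's lemma gives finitely many $x_i\in\partial\Omega$ such that, with $\ell_i=\ell(x_i)$, the balls $B(x_i,\ell_i)$ cover $\partial\Omega$ and the balls $B(x_i,\ell_i/5)$ are disjoint. Write
$$B_i^\alpha=B(x_i,\alpha\ell_i),\qquad Q_i^\alpha=\Omega\cap B_i^\alpha,\qquad L=\sum_i\ell_i\gtrsim1 .$$
The balls $B_i^{100}$ have bounded overlap, and intersecting ones have comparable radii. Write $k\sim i$ if $B_k^2\cap B_i^2\ne\emptyset$. In that case $B_k^1\subset B_i^6$.

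Let $p_i$ be the mean of $p$ over $Q_i^1\cap\{d>\ell_i/2\}$. Define $\rho_i$ by $p(\rho_i)=p_i$, and put $h_i=h(\rho_i)$. Set
$$E_i=\ell_i+\int_{Q_i^{11}}|\nabla u|^2,\qquad P_i=\ell_i+\ell_i^2p_i,\qquad Y_i=\ell_i^{-5}\|u\|_{L^1(Q_i^9)}^2,$$
$$O_i=Q_i^6\cap\{d>\theta\ell_i/2\},\qquad W_i=Q_i^2\cap\{d<3\theta\ell_i\},$$
$$\Pi_i=|\nabla u|+\rho|u|^2+\sum_{k\sim i}|p-p_k| .$$

By construction $\|p\|_{L^2(Q_i^{11})}\le1$. Since $2\gamma>6$, it follows that
$$\|\rho\|_{L^6(Q_i^{11})}\lesssim1,\qquad P_i\lesssim\ell_i^{1/2}.\tag{5}$$
Consequently, for $k\sim i$,
$$\|u\|_{L^6(Q_i^{11})}^2+\|\rho|u|^2\|_{L^2(Q_i^{11})}+\|p-p_k\|_{L^2(Q_i^{11})}^2\lesssim E_i .\tag{6}$$
The first two bounds follow from the Sobolev and Hölder inequalities. For the third, the norm is $\lesssim E_i^{1/2}+E_i$ by Nečas's inequality, and it is also $\lesssim1$. Hardy's inequality, applied to a cutoff of $u-u_B$, gives
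$$\|u\|_{L^2(Q_i^{10}\cap\{d<\sigma\})}\lesssim\sigma E_i^{1/2}+\sigma^{1/2}\ell_i .\tag{7}$$

Call $i$ *good* if $E_i\le KP_i$, and *bad* otherwise. For good $i$, (5) and (6) give
$$E_i^2+\|\rho|u|^2\|^2_{L^2(Q_i^{11})}\le C_*\ell_i .\tag{8}$$

There are two kinds of good index. If $\ell_ip_i\le1$, then $E_i\le2K\ell_i$. If $\ell_ip_i>1$, put $\beta=1-\rho/\rho_i$. Then $|\beta|\le|p-p_i|/p_i$, so on $Q_i^{11}$
$$\|\beta\|_2\lesssim E_i^{1/2}/p_i,\qquad\|\beta u\|_{3/2}\lesssim E_i/p_i\le2K\ell_i^2,\qquad\operatorname{div}u=\operatorname{div}(\beta u).\tag{9}$$

The next lemma is the central local estimate. In a good ball, $u$ vanishes linearly at the boundary up to an error of bounded mean.

**Lemma 4.** *Let $i$ be good. For measurable $O\subset Q_i^8$ and $0<\sigma\le6\ell_i$,*

$$\int_O|u|\le C\ell_i^{-3/2}Y_i^{1/2}\int_Od+C_*\ell_i^3,\tag{10}$$

$$\int_{O_i\cap\{d<\sigma\}}\Big(|\nabla u|^2+\frac{|u|^2}{d^2}\Big)\le C\frac{\sigma}{\ell_i}Y_i+C_*\ell_i,\qquad\int_{O_i}\Pi_i^2\le CY_i+C_*\ell_i .\tag{11}$$

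*Proof.* We drop the index from $\ell_i,E_i,B_i,Q_i$. If $\ell p_i\le1$, then (10) follows from (6). Assume $\ell p_i>1$. Take $\chi\in C_c^\infty(B^{10})$ with $0\le\chi\le1$, $\chi=1$ on $B^9$ and $|\nabla\chi|\lesssim1/\ell$. We claim that
$$\Big|\int\chi\pi\operatorname{div}u\Big|\le C_*\ell^2\big(\|\pi\|_\infty+\|\nabla\pi\|_3\big)\qquad(\pi\in L^\infty\cap W^{1,3}).\tag{12}$$

Let $s=\ell^2/E\le\ell$ and $\eta=\zeta(d/s)$. Then
$$\int\eta\chi|\operatorname{div}u|\lesssim E^{1/2}(s\ell^2)^{1/2}=\ell^2 .$$
The rest of the integral in (12) equals $-\int\beta u\cdot\nabla((1-\eta)\chi\pi)$. By (7) and (9),
$$\int\chi|\beta u||\nabla\eta|\lesssim\frac{E^{1/2}}{p_i}\big(E^{1/2}+s^{-1/2}\ell\big)=\frac{2E}{p_i}\le C_*\ell^2 .$$
The remaining term is at most $\|\beta u\|_{L^{3/2}(Q^{10})}\|\nabla(\chi\pi)\|_3$, and $\|\nabla\chi\|_3\lesssim1$. This proves (12).

Choose $0\le\xi\in C_c^\infty(\Omega\setminus\overline{B^9})$ with $\int\xi=1$, and put
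$$c=\int\chi\operatorname{div}u-\int_{\partial\Omega}\chi a .$$
By (12), $|c|\le C_*\ell^2$. Let $u'\in H^1(\Omega)$ solve the Stokes problem
$$\operatorname{div}u'=\chi\operatorname{div}u-c\xi,\qquad u'|_{\partial\Omega}=\chi u_B,$$
$$\mu\int\nabla u':\nabla z=\int_{Q^{10}}(\rho u\otimes u:\nabla z+\rho f\cdot z)\quad\text{for solenoidal }z\in H^1_0 .$$
The choice of $c$ is exactly the compatibility condition.

We estimate $u'$ by duality. Let $|\Phi|\le\mathbf 1_{Q^{10}}$, and solve $-\mu\Delta z+\nabla\pi=\Phi$ as in (T2). Use (T2) with $q=2,3,6$, together with $\|g\|_\infty^2\lesssim\|g\|_6\|g\|_{W^{1,6}}$. This gives
$$\|\nabla z\|_\infty+\|\pi\|_\infty+\|\nabla\pi\|_3\lesssim\ell,$$
and hence $|z|\lesssim\ell^2$ on $Q^{10}$. Now
$$\int u'\cdot\Phi=\mu\int\nabla u':\nabla z-\int\pi\operatorname{div}u'-\int_{\partial\Omega}(\mu\partial_nz-\pi n)\cdot\chi u_B .$$
Each term is bounded by $C_*\ell^3$: the first by (5) and (8), the second by (12), and the third directly. Thus $\|u'\|_{L^1(Q^{10})}\le C_*\ell^3$.

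The difference $u-u'$ solves the homogeneous Stokes system in $Q^9$ and vanishes on $\partial\Omega\cap B^9$. So (T3) proves (10).

For either kind of good index, cover $O_i\cap\{d<\sigma\}$ by a Vitali family of balls $B(y,r)$, centered in this set, with $r=d(y)/8$. There are at most $C_*$ of them, their doubles lie in $Q^8$, and $\sum r^3\lesssim\sigma\ell^2$. By Lemma 3, (8) and (10), each contributes at most $C(r/\ell)^3Y_i+C_*\ell$. This gives the first bound in (11). The second follows by taking $\sigma=6\ell$ and using (8) and Nečas's inequality on $O_i$. ∎

## 5. The energy outside the boundary layer

Define a normal cutoff and a lateral cutoff by
$$\omega(x)=\zeta\Big(\frac{d(x)}{\theta\ell(x)}\Big),\qquad t(x)=\min_{j\text{ bad}}\min\Big\{1,\Big(\frac{|x-x_j|}{\ell_j}-11\Big)^+\Big\},$$
with $t=1$ if there is no bad index. The support of $\omega$ lies in $\bigcup_i B_i^{3/2}$. Choose Lipschitz functions $0\le\chi_i\le1$, supported in $B_i^2$, whose sum is 1 on this union. We require $|\nabla\chi_i|\lesssim1/\ell_i$, and $\chi_i\gtrsim1$ on $B_i^1$. Put
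$$V=(1-t\omega)u,\qquad\bar p=\sum_i\chi_ip_i,\qquad\bar h=\sum_i\chi_ih_i .$$

**Proposition 5.** *One can choose $K$ and $\theta$, depending only on the data, so that*
$$\|V\|_{H^1}^2+\int_{\partial\Omega}(a^+)^2\bar p\lesssim L+R^{2/\gamma}+\Big(\int_{\Gamma_{\rm in}}\bar p\Big)^{1-1/\gamma}.\tag{13}$$

*Proof.* Let $X=\int(1-t\omega)|\nabla u|^2$ and $Y=\sum_iY_i$. Let $\mathcal N$ be the set of $i$ such that $B_i^2$ meets $B_j^{12}$ for some bad $j$. The cutoffs have these properties:

- $t=0$ on $B_j^{11}$ for bad $j$. Hence $t\omega$ vanishes in $\Omega$ outside the sets $W_i$ with $i$ good.
- On $B_i^2$ we have $|\nabla t|\lesssim1/\ell_i$, and $t=1$ there if $i\notin\mathcal N$.
- On $Q_i^2$ we have $|\nabla\omega|\lesssim(\theta\ell_i)^{-1}\mathbf 1_{O_i\cap W_i}$.

For good $i$, (10) and (11) give
$$\int_{W_i}|u|\le C\theta^2\ell_i^{5/2}Y_i^{1/2}+C_*\ell_i^3,\qquad\int_{W_i}|u|^2|\nabla\omega|^2\le C\theta Y_i+C_*\ell_i .\tag{14}$$

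**Step 1: balls near bad balls.** Bounded overlap gives $\sum_{j\text{ bad}}E_j\lesssim X+L$. If $i$ is good and $k\sim i$, then (6) gives $P_i\le CP_k+C(K\ell_iP_i)^{1/2}$. Hence
$$P_i\le CP_k+C_*\ell_i .$$

Each $i\in\mathcal N$ is joined to a bad index by a $\sim$-chain of bounded length. To obtain it, cover a short boundary curve from $x_i$ to a bad center by balls $B_k^1$. Stopping at the first bad index $j$ of the chain gives $P_i\le CE_j/K+C_*\ell_i$. Each $j$ is used boundedly often. Therefore
$$\sum_{\mathcal N}P_i\le\frac CKX+C_*L,\qquad\sum_{\mathcal N}E_i\le CX+C_*L .\tag{15}$$

**Step 2: control of $V$ and $Y$.** By (7), (14) and (15),
$$\|\nabla V\|_2^2\le CX+C\theta Y+C_*L .$$
The trace of $V$ is bounded, so Poincaré's inequality gives
$$\ell_i^{-5}\|V\|^2_{L^1(Q_i^9)}\lesssim\|\nabla V\|^2_{L^2(Q_i^9)}+\ell_i .$$
Write $u=V+t\omega u$ and estimate $t\omega u$ by (14). Summing over $i$ gives $Y\le C\|\nabla V\|_2^2+C\theta^4Y+C_*L$. For small $\theta$ we conclude that
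$$Y+\|V\|_{H^1}^2\le CX+C_*L .\tag{16}$$

**Step 3: the extension.** Let $\psi$ be a Lipschitz extension of $a^+/(1+\|a\|_\infty)$ with values in $[0,1]$, and put $\psi_i=\psi(x_i)$. Apply (4) with
$$\tau=t(1-\psi),\qquad w=1-\tau\omega,\qquad U=(1-\tau)\omega u_B .$$
This amounts to using $\omega(\tau u+(1-\tau)u_B)$ as the extension of the boundary velocity. The left side of (4) is at least $\mu X$. By (5), (6) and (8), the force term is at most
$$CR^{1/\gamma}(1+\|V\|_{H^1})+C_*L .$$

**Step 4: the terms containing $\nabla w$.** Test (1) with $(1-w)\bar h\ge0$ and use $m\ge0$:
$$\int\rho\bar h\,u\cdot\nabla w\le\int(1-w)\rho u\cdot\nabla\bar h+C\int_{\Gamma_{\rm in}}\bar h .$$
By (3), $\rho|h-\bar h|\lesssim\Pi_i$ on $W_i\cap\operatorname{supp}\omega$. So the first integral on the right of (4) is at most
$$C\int_{\Gamma_{\rm in}}\bar h+C\sum_{i\text{ good}}\int_{W_i}|u|\big(|\nabla\omega|\Pi_i+|\nabla\tau|\Pi_i+\omega\rho|\nabla\bar h|\big).$$
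We estimate the three terms for a good index $i$.

First, (11), (14) and Young's inequality give
$$\int_{W_i}|u||\nabla\omega|\Pi_i\le C\theta^{1/2}Y_i+C_*\ell_i .$$

Second, $|\nabla\tau|\lesssim1+\ell_i^{-1}\mathbf 1_{i\in\mathcal N}$. By (6)–(8),
$$\ell_i^{-1}\int_{W_i}|u|\Pi_i\le C\theta E_i+C_*\ell_i .\tag{17}$$
Since $E_i\le C_*$, the second term is at most $C\theta E_i\mathbf 1_{i\in\mathcal N}+C_*\ell_i$.

Third, $\omega|\nabla\bar h|\lesssim\ell_i^{-1}\sum_{k\sim i}|h_k-h_i|$ on $W_i$. If $\ell_ip_i\le1$, use $\rho|h_k-h_i|\lesssim\Pi_i$ and (17) to get the bound $C_*\ell_i$. Otherwise, (3) and (11) give
$$\rho|h_k-h_i|\lesssim(1+|\beta|)|p_k-p_i|\le(1+|\beta|)\,\ell_i^{-3/2}\big(CY_i^{1/2}+C_*\ell_i^{1/2}\big).$$
By (9), $\|\beta u\|_{L^1(W_i)}\le C_*\ell_i^3$. Together with (14), this bounds the third term by $C\theta^2Y_i+C_*\ell_i$.

**Step 5: the terms containing $\nabla U$.** Put $U_i=\chi_iU$. The second integral on the right of (4) is $\sum_iJ_i$, where
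$$J_i=\int_{W_i}\big(S-\rho u\otimes u-(p-p_i)I\big):\nabla U_i-p_i\int_{\partial\Omega}\chi_i(1-\tau)a .$$

Suppose $i\in\mathcal N$. Then $|\nabla U_i|\lesssim(\theta\ell_i)^{-1}$ and $\|\nabla U_i\|_2\le C_*\ell_i^{1/2}$. By (5)–(7), the convective part is at most
$$C\|\rho\|_{L^6(W_i)}\|u\|_{L^3(W_i)}\frac{\|u\|_{L^2(W_i)}}{\theta\ell_i}\le C\theta^{1/6}E_i^{1/2}\big(E_i^{1/2}+C_*\ell_i^{1/2}\big).$$
Using (6) for the other parts, we obtain
$$J_i\le C\theta^{1/6}E_i+CP_i+C_*\ell_i .$$

Suppose $i\notin\mathcal N$. Then $i$ is good and $1-\tau=\psi$ on $B_i^2$, so $\|\nabla U_i\|_2\le C_*(\psi_i+\ell_i)\ell_i^{1/2}$. On $\partial\Omega\cap B_i^2$ we have $\psi a\ge\psi^2\ge\psi_i^2/2-C\ell_i^2$. By (5), (6) and (8), there is $c_0>0$, independent of $K$ and $\theta$, such that
$$J_i\le C_*\psi_i(\ell_iP_i)^{1/2}-2c_0\psi_i^2P_i+C_*\ell_i\le-c_0\psi_i^2P_i+C_*\ell_i .$$

**Step 6: absorption.** Collecting the estimates gives
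$$\begin{aligned}\mu X+c_0\sum_i\psi_i^2P_i\le{}&C\theta^{1/2}Y+C\sum_{\mathcal N}(\theta^{1/6}E_i+P_i)+C_*L\\&+C\int_{\Gamma_{\rm in}}\bar h+CR^{1/\gamma}(1+\|V\|_{H^1}).\end{aligned}$$
By (15) and (16), the first two terms on the right are at most $C(\theta^{1/6}+K^{-1})X+C_*L$. Fix $K$ large and $\theta$ small to absorb the multiple of $X$. The last term is handled by (16) and Young's inequality.

Finally, $\int_{\partial\Omega}(a^+)^2\bar p\lesssim\sum_i\psi_i^2P_i+L$, and $\bar h\lesssim\bar p^{\,1-1/\gamma}$ on $\partial\Omega$ by concavity. Hölder's inequality and (16) give (13). ∎

## 6. Proof of Theorem B

Suppose there is a sequence of weak solutions as in Theorem B with $R\to\infty$. We omit the sequence index and pass to subsequences freely. The parameters $K$ and $\theta$ are now fixed.

**Step 1: splitting the pressure.** The indices with $\ell_i=10^{-3}R^{-1/2}$ contribute at most $CR^{1/2}$ to $L$. All other indices satisfy
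$$\int_{Q_i^{1000}}p^2=1 .\tag{18}$$
For dyadic $\sigma$, let $n_\sigma$ be the number of the latter with $\sigma/2<\ell_i\le\sigma$. For fixed $\sigma$, their balls $B_i^{1000}$ have bounded overlap. Thus $n_\sigma\lesssim\min(\sigma^{-2},R^2)$, and $L\lesssim R$.

By (5), (6) and (8),
$$\|t\omega\rho|u|^2\|_2^2\lesssim L\lesssim R,\qquad\|t\omega\rho u\|_3^2\lesssim\Big(\sum_iE_i^{3/2}\Big)^{2/3}\le\sum_iE_i\lesssim R .\tag{19}$$
The momentum equation can be written as
$$\nabla p=\operatorname{div}T+F,\qquad T=S-t\omega\rho u\otimes u,\qquad F=\rho f-\rho u\cdot\nabla V .$$
By (19), $\|T\|_2\lesssim R^{1/2}$ and
$$\|F\|_{6/5}\lesssim R^{1/\gamma}(1+\|V\|_{H^1}^2)+R^{1/2}\|V\|_{H^1}.\tag{20}$$

Solve the Stokes problem $-\Delta z+\nabla g=F$, normalized by $\int g=\int p$. Then $\nabla(p-g)=\operatorname{div}(T-\nabla z)$. Testing with $z$ gives $\|\nabla z\|_2\le\|T\|_2$. Hence (T1) and (T2) yield
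$$\|p-g\|_2\lesssim R^{1/2},\qquad\|\nabla g\|_{6/5}\lesssim\|F\|_{6/5}.\tag{21}$$

**Step 2: the natural scaling.** Put $G=R+\|g\|_{W^{1,6/5}}$. For an index counted by $n_\sigma$, (18) and Sobolev's inequality on $Q=Q_i^{1000}$ give
$$1\lesssim\|p-g\|_{L^2(Q)}+\|\nabla g\|_{L^{6/5}(Q)}+\sigma^{-3/2}\|g\|_{L^1(Q)}.$$
One of the three terms is therefore bounded below. Since $\|g\|_{L^1(\{d<1000\sigma\})}\lesssim\sigma G$, we obtain
$$n_\sigma\lesssim\min\big(\sigma^{-2},\,R+G^{6/5}+\sigma^{-1/2}G\big).$$
Summing $\sigma n_\sigma$ over dyadic $\sigma$ gives $L\lesssim G^{2/3}$.

The trace and Poincaré inequalities give
$$\int_{\partial\Omega\cap B_i^2}|g-p_i|\lesssim\|\nabla g\|_{L^1(Q_i^2)}+\ell_i^{1/2}\|p-g\|_{L^2(Q_i^2)}.$$
All the sets $Q_i^2$ lie in $\{d<R^{-1/2}\}$. Summing over $i$,
$$\|\bar p-g\|_{L^1(\partial\Omega)}\lesssim R^{-1/12}G+(LR)^{1/2}.\tag{22}$$

In particular $\|\bar p\|_{L^1(\partial\Omega)}\lesssim G$. Since $\gamma>3$,
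$$2/\gamma<2/3<1-1/\gamma .\tag{23}$$
So (13) gives $\|V\|_{H^1}^2\lesssim G^{1-1/\gamma}$. Then (20) and (21) give $G\lesssim R+R^{1/\gamma}G^{1-1/\gamma}$, that is, $G\lesssim R$. We have proved
$$L\lesssim R^{2/3},\qquad\|V\|_{H^1}^2+\int_{\partial\Omega}(a^+)^2\bar p\lesssim R^{1-1/\gamma},\qquad\|\bar p-g\|_{L^1(\partial\Omega)}=o(R).\tag{24}$$

**Step 3: the Euler limit.** We may assume that $g/R\rightharpoonup\hat p$ in $W^{1,6/5}$, with strong convergence in $L^1(\Omega)$ and $L^1(\partial\Omega)$. By (21), $p/R\to\hat p\ge0$ almost everywhere. Hence $R^{-1/\gamma}\rho\to\hat\rho=(\hat p/A)^{1/\gamma}$ in $L^q$ for every $q<2\gamma$.

Also $R^{-(1-1/\gamma)/2}V\rightharpoonup\hat V$ in $H^1$. The traces of $V$ are bounded, so $\hat V\in H^1_0$. By (19) and $2\gamma>6$,
$$R^{-(1+1/\gamma)/2}\rho u\to\hat\rho\hat V\quad\text{strongly in }L^3 .$$
Passing to the limit in the equations gives
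$$\operatorname{div}(\hat\rho\hat V)=0,\qquad\nabla\hat p=-\hat\rho\hat V\cdot\nabla\hat V .\tag{25}$$

The trace of $\hat p$ is constant on each component of $\partial\Omega$. (For the incompressible version of this fact, see [1, 11].) Indeed, $k=(1+\hat p)^{1-1/\gamma}$ satisfies $|\nabla k|\lesssim|\hat V||\nabla\hat V|$. By Hardy's inequality, $\int|\nabla k|/d<\infty$. Thus $\int_{\{d=\sigma_j\}}|\nabla k|\to0$ along some sequence $\sigma_j\to0$. Poincaré's inequality on these surfaces shows that the trace of $k$, and hence that of $\hat p$, is locally constant.

By (24), $\hat p=0$ on $\Gamma_{\rm out}$. We claim that $\hat p=0$ on $\Gamma_{\rm in}$ as well. In case (II) this follows from local constancy. In case (III), the mass bound gives $\hat\rho=0$, so $\hat p\equiv0$. In case (I), multiply the second equation of (25) by $x$:
$$\int\big(\hat\rho|\hat V|^2+3\hat p\big)=\int_{\partial\Omega}\hat p\,x\cdot n .$$
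On the outer component $\hat p=0$. On each inner component, $\hat p$ is a nonnegative constant and the integral of $x\cdot n$ is negative. So the right side is nonpositive, and again $\hat p\equiv0$.

**Step 4: the contradiction.** We now have $\int_{\Gamma_{\rm in}}\bar p=o(R)$. By (13), (23) and (24),
$$\|V\|_{H^1}^2=o(R^{1-1/\gamma}).$$
Then (20) and (21) give $\|\nabla g\|_{6/5}=o(R)$. Thus $\hat p$ is constant, and by Step 3 it is zero. Sobolev's inequality and (21) give $\|p\|_2=o(R)$.

By (19), also $\int\rho|u|^2\lesssim R^{1/\gamma}\|V\|_{H^1}^2+R^{1/2}=o(R)$. Finally, (4) with $w=1$ and $U=u_B$ yields
$$\|\nabla u\|_2^2\lesssim\int(\rho|u|^2+p)+R^{1/\gamma+1/2}=o(R).$$
This contradicts the definition of $R$. ∎

## 7. Proof of Theorem A

We combine artificial diffusion and Lions's effective viscous flux [14] with a degree argument. The argument needs Theorem B only for exact solutions.

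Put $\kappa=M/|\Omega|$ in case (III), and $\kappa=0$ otherwise. For $0<\varepsilon<1$ and $0\le s\le1$, set $j=\rho u-\varepsilon\nabla\rho$ and consider

$$-\int j\cdot\nabla\varphi+\varepsilon\int(\rho-s\kappa)\varphi+\int_{\partial\Omega}(a^+\rho-sa^-\rho_B)\varphi=0\qquad(\varphi\in H^1),\tag{26}$$

$$-\operatorname{div}S+\nabla p(\rho)=\rho f-j\cdot\nabla u,\qquad u=u_B+v,\quad v\in W_0^{1,4}.\tag{27}$$

**Step 1: a compact map.** Fix $\varepsilon$, $s$ and $v$. Then $u$ is bounded, and (26) is a linear Fredholm problem of index zero for $\rho\in H^1$. Testing with $\min(\rho^-/e,1)$, $e>0$, and using Young's inequality gives
$$\varepsilon\int\rho^-\min(\rho^-/e,1)\le\frac{e}{4\varepsilon}\|u\|_2^2 .$$
Letting $e\to0$ shows that every solution is nonnegative. Applied to $\pm\rho$ in the homogeneous problem, this proves uniqueness, and hence existence.

Testing with $1$ and $\rho$ and interpolating bounds $\rho$ in $H^1$. By (T2), $\rho$ is then bounded in $W^{1,6}$, and next in $W^{1,12}$. For fixed $\varepsilon$, these bounds are uniform on bounded sets of $(s,v)$. By uniqueness, $\rho$ depends continuously on $(s,v)$, weakly in $W^{1,12}$ and strongly in $C(\overline\Omega)$.

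Define $\mathcal T_\varepsilon(s,v)$ by solving the Lamé system with right side $\rho f-j\cdot\nabla u-\nabla p(\rho)\in L^3$ and boundary value $u_B$, and then subtracting $u_B$. Since $W^{2,3}$ embeds compactly in $W^{1,4}$, this map is continuous and compact. Its fixed points are the solutions of (26)–(27).

For convex $b\in C^2[0,\infty)$ and Lipschitz $\varphi\ge0$, testing (26) with $\varphi b'(\rho)$ gives

$$\begin{aligned}&\varepsilon\int\big(\varphi b''|\nabla\rho|^2+b'\nabla\rho\cdot\nabla\varphi+(\rho-s\kappa)b'\varphi\big)+\int_{\partial\Omega}a^+b\varphi\\&\qquad+\int\big(\varphi(\rho b'-b)\operatorname{div}u-b\,u\cdot\nabla\varphi\big)\le\int_{\partial\Omega}a^-b(s\rho_B)\varphi .\end{aligned}\tag{28}$$

On the inflow boundary we used $b(\rho)+b'(\rho)(s\rho_B-\rho)\le b(s\rho_B)$.

**Step 2: conditional bounds.** Let $\Lambda=\|u\|_4+\|\rho\|_\gamma$. By Theorem B, there is $\Lambda_0$ such that $\Lambda\le\Lambda_0$ for every weak solution with inflow density $s\rho_B$, $0\le s\le1$, and with mass $sM$ in case (III).

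Consider solutions of (26)–(27) with $\Lambda\le\Lambda_0+1$. We derive bounds independent of $\varepsilon$ and $s$. By (28) with $b=H$ and $\varphi=1$, we have $\int p\operatorname{div}u\le C$. Moreover,
$$\int(j\cdot\nabla v)\cdot v=\frac\varepsilon2\int(\rho-s\kappa)|v|^2\ge-C,\qquad\Big|\int(j\cdot\nabla u_B)\cdot v\Big|\lesssim1+\|v\|_{H^1}.$$
In the last estimate the term containing $\nabla\rho$ is integrated by parts. Testing (27) with $v$ now gives $\|u\|_{H^1}\le C$.

By (28) with $b=\rho^2$ and $\varphi=1$,
$$\varepsilon\|\nabla\rho\|_2^2+\int_{\partial\Omega}a^+\rho^2\lesssim1+\|\rho\|_6^2 .$$
Apply (T2) to (26), viewed as a Neumann problem for $\varepsilon\rho$. Traces of $W^{1,3/2}$ functions lie in $L^2(\partial\Omega)$, so
$$\|\varepsilon\rho\|_{W^{1,3}}+\|j\|_3\lesssim1+\|\rho\|_6 .$$
Thus $\|j\cdot\nabla u\|_{6/5}\lesssim1+\|\rho\|_6$, and Nečas's inequality gives $\|\rho\|_{2\gamma}^\gamma\lesssim1+\|\rho\|_6$. Therefore
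$$\|u\|_{H^1}+\|\rho\|_{2\gamma}+\|j\|_3+\sqrt\varepsilon\,\|\nabla\rho\|_2+\|a^+\rho\|_{L^2(\partial\Omega)}\le C .\tag{29}$$

For fixed $\varepsilon$, these solutions are also bounded in $W^{1,4}$. Indeed, (T2) improves the $W^{1,3}$ bound on $\rho$ to $W^{1,5}$ and then to $W^{1,6}$. So $j$ is bounded in $L^6$. Equation (27) then bounds $u$ in $W^{2,3/2}$, and next in $W^{2,2}$.

**Step 3: compactness.** Take a sequence of such solutions with $\varepsilon\to0$ and $s_\varepsilon\to s$. Along a subsequence, $\rho_\varepsilon\rightharpoonup\rho$ in $L^{2\gamma}$, $u_\varepsilon\rightharpoonup u$ in $H^1$, and $a^+\rho_\varepsilon\rightharpoonup m$ in $L^2(\partial\Omega)$. By (29), the limit satisfies (1) with inflow density $s\rho_B$. In this step, overlines denote weak limits.

Put $\nu=2\mu+\lambda>0$. Taking the divergence of (27) gives
$$\Delta(p_\varepsilon-\nu\operatorname{div}u_\varepsilon)=\operatorname{div}(\rho_\varepsilon f-j_\varepsilon\cdot\nabla u_\varepsilon).$$
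So $p_\varepsilon-\nu\operatorname{div}u_\varepsilon$ is bounded in $W^{1,6/5}_{\rm loc}$, and hence precompact in $L^{3/2}_{\rm loc}$. It follows that
$$\nu\big(\overline{\rho\operatorname{div}u}-\rho\operatorname{div}u\big)=\overline{\rho\,p(\rho)}-\rho\,\overline{p(\rho)}=:\Theta .$$
Here $\Theta$ is the weak limit in $L^{3/2}$ of
$$(p(\rho_\varepsilon)-p(\rho))(\rho_\varepsilon-\rho)\ge A|\rho_\varepsilon-\rho|^{\gamma+1}.$$

Use (28) with $0\le\varphi\in\mathcal D$ and $b(r)=(r+e)\log(r+e)$. Let $\varepsilon\to0$ and then $e\to0$. The second limit is justified because $b(r)-r\log r$ and $rb'(r)-b(r)-r$ are $o(1)(1+r)$, uniformly in $r\ge0$. Subtracting the identity of Lemma 1(a) gives
$$\nu^{-1}\int\varphi\,\Theta\le\int z\,u\cdot\nabla\varphi,\qquad z=\overline{\rho\log\rho}-\rho\log\rho .$$
Since $0\le z\in L^2$, Lemma 1(b) yields $\Theta=0$. Thus $\rho_\varepsilon\to\rho$ in $L^q$ for all $q<2\gamma$.

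Consequently $j_\varepsilon\to\rho u$ in $L^2$, and we may pass to the limit in (27). The limit is a weak solution, and $\Lambda$ converges along the subsequence. In case (III), taking $\varphi=1$ in (26) shows that its mass is $sM$.

**Step 4: degree.** For all sufficiently small $\varepsilon$, no solution of (26)–(27), for any $s$, has $\Lambda=\Lambda_0+1$. Otherwise Step 3 would produce a weak solution with $\Lambda=\Lambda_0+1$, contrary to the choice of $\Lambda_0$.

Fix such an $\varepsilon$. By Step 2, for large $C_\varepsilon$ there is no fixed point on the relative boundary of the open set
$$\{(s,v)\in[0,1]\times W_0^{1,4}:\ \Lambda<\Lambda_0+1,\ \|v\|_{W^{1,4}}<C_\varepsilon\}.$$
At $s=0$ we have $\rho=0$, so $\mathcal T_\varepsilon(0,\cdot)$ is constant. Its value gives a weak solution with zero density, and therefore lies in this set. The Leray–Schauder degree at $s=0$ is 1.

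By homotopy invariance [12], there is a fixed point at $s=1$ with $\Lambda<\Lambda_0+1$. Letting $\varepsilon\to0$ and applying Step 3 proves Theorem A. ∎

## References

1. C. J. Amick, Existence of solutions to the nonhomogeneous steady Navier–Stokes equations, *Indiana Univ. Math. J.* 33 (1984).
2. J. Březina, E. Feireisl, A. Novotný, Globally bounded trajectories for the barotropic Navier–Stokes system with general boundary conditions, *Comm. Partial Differential Equations* 45 (2020).
3. T. Chang, B. J. Jin, A. Novotný, Compressible Navier–Stokes system with general inflow-outflow boundary data, *SIAM J. Math. Anal.* 51 (2019).
4. I. S. Ciuperca, E. Feireisl, M. Jai, A. Petrov, A rigorous derivation of the stationary compressible Reynolds equation via the Navier–Stokes equations, arXiv:1705.07022.
5. R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, *Invent. Math.* 98 (1989).
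6. E. Feireisl, Y.-S. Kwon, Asymptotic stability of solutions to the Navier–Stokes–Fourier system driven by inhomogeneous Dirichlet boundary conditions, arXiv:2109.00980.
7. E. Feireisl, A. Novotný, Stationary solutions to the compressible Navier–Stokes system with general boundary conditions, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 35 (2018), 1457–1475.
8. G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., Springer, 2011.
9. M. Giaquinta, *Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems*, Princeton, 1983.
10. M. Giaquinta, G. Modica, Nonlinear systems of the type of the stationary Navier–Stokes system, *J. Reine Angew. Math.* 330 (1982).
11. L. V. Kapitanskii, K. Pileckas, On spaces of solenoidal vector fields and boundary value problems for the Navier–Stokes equations in domains with noncompact boundaries, *Trudy Mat. Inst. Steklov.* 159 (1983).
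12. J. Leray, J. Schauder, Topologie et équations fonctionnelles, *Ann. Sci. École Norm. Sup.* 51 (1934).
13. J. Leray, Étude de diverses équations intégrales non linéaires et de quelques problèmes que pose l'hydrodynamique, *J. Math. Pures Appl.* 12 (1933).
14. P.-L. Lions, *Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models*, Oxford, 1998.
15. P. B. Mucha, T. Piasecki, Stationary compressible Navier–Stokes equations with inflow condition in domains with piecewise analytical boundaries, arXiv:1409.6886.
16. B. Muha, Š. Nečasová, M. Pokorný, S. Trifunović, J. T. Webster, Steady weak solutions to an inflow/outflow driven compressible fluid-structure interaction problem, arXiv:2603.26421.
17. P. I. Plotnikov, E. V. Ruban, J. Sokołowski, Inhomogeneous boundary value problems for compressible Navier–Stokes equations: well-posedness and sensitivity analysis, *SIAM J. Math. Anal.* 40 (2008).
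18. P. I. Plotnikov, W. Weigant, Steady 3D viscous compressible flows with adiabatic exponent $\gamma\in(1,\infty)$, arXiv:1312.5829.
19. Z. Shen, $L^p$ estimates for Schrödinger operators with certain potentials, *Ann. Inst. Fourier* 45 (1995).
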